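\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Be}{Be}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
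\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\ul}[1]{\underline{#1}}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exm}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title[Genuine equivariant spectra as motivic localizations]{Genuine equivariant spectra for compact Lie groups as motivic localizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Behrens and Shah proved that $p$-complete genuine $C_2$-spectra form a localization of $p$-complete cellular real motivic spectra. We extend this to every compact Lie group $\Gamma$ with a homomorphism to $C_2$, with no cellularity hypothesis: $p$-complete genuine $\Gamma$-spectra are obtained from motivic spectra over a real algebraic stack $\BB\Gamma$ by inverting one element, which does not depend on $\Gamma$. We also prove an integral form of the theorem, determine the $\Gamma$-spectra for which no completion is needed, and find the sharp range of representation degrees in which nothing needs to be inverted.
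\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\SH(k)$ for the $\infty$-category of motivic spectra over a field $k$, and $\Sp^\Gamma$ for that of genuine $\Gamma$-spectra, where $\Gamma$ is a compact Lie group. The complex points of a real variety carry the conjugation action, and this gives an adjunction
$$ \Be : \SH(\RR) \rightleftarrows \Sp^{C_2} : \Sing. $$
The left adjoint, Betti realization, takes $S^{i,j}$ to $S^{(i-j)+j\sigma}$. It takes the class $\rho:\one\to\GG_m$ of $-1$ to the Euler class $a$ of the sign representation $\sigma$.

\subsection*{Known localization theorems}

A left adjoint is a \emph{localization} if its right adjoint is fully faithful. Our starting point is the following result.

\begin{thm}[Behrens--Shah \cite{BS}]\label{thm:BS}
For each prime $p$, the functor $\SH_{\mathrm{cell}}(\RR)^\wedge_p\to(\Sp^{C_2})^\wedge_p$ induced by $\Be$ is a localization. For $E$ cellular and $p$-complete, $\pi_{*,*}E^\wedge_\rho[\tau^{-1}]$ computes the homotopy of the Borel completion of $(\Be E)^\wedge_p$.
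\end{thm}

Elmanto and Shah \cite{ES} later proved the first assertion without cellularity. Burklund, Hahn and Senger \cite{BHS} found an invertible $\LL\in\SH(\RR)$ and a $p$-adic map
$$ t:\one\to\LL, $$
which they call \emph{ta}, and showed that on Artin--Tate objects the localization inverts $t$. Over $\CC$ the map $t$ becomes $\tau:S^{0,0}\to S^{0,1}$, and $\SH(\CC)^\wedge_p[\tau^{-1}]\simeq\Sp^\wedge_p$ by \cite{BaEt,BEO}. Allen and Piessevaux \cite{AP} obtained the analogous description of $(\Sp^A)^\wedge_p$, for $A$ finite abelian, from cellular $A$-equivariant motivic spectra over $\CC$.

\subsection*{Statement of results}

We treat all compact Lie groups and all motivic spectra at once. An \emph{augmented group} is a compact Lie group $\Gamma$ with a continuous homomorphism
$$ \epsilon:\Gamma\to C_2=\mathrm{Gal}(\CC/\RR), $$
possibly trivial. We always write $K=\ker\epsilon$. Let $\ul\Gamma$ be the real algebraic group whose coordinate ring consists of the real representative functions on $\Gamma$, so that $\ul\Gamma(\RR)=\Gamma$. It acts on $\Spec\CC$ through $\epsilon$, and we put
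$$ q:\BB\Gamma:=[\Spec\CC/\ul\Gamma]\to\Spec\RR. $$
Thus $\BB C_2=\Spec\RR$ and $\BB e=\Spec\CC$. Hoyois' genuine equivariant motivic spectra \cite{Hoy} admit a Betti realization
$$ \Be:\SH(\BB\Gamma)\rightleftarrows\Sp^\Gamma:\Sing. $$

\begin{thm}[see Thm.~\ref{thm:loc}]\label{thm:A}
For every augmented group $\Gamma$ and every prime $p$, the $p$-complete Betti realization is a localization, and it induces an equivalence
$$ \SH(\BB\Gamma)^\wedge_p[t^{-1}]\xrightarrow{\ \simeq\ }(\Sp^\Gamma)^\wedge_p. $$
\end{thm}

For instance, let $G$ be any linear algebraic group over $\CC$ or $\RR$, and let $K\subset G(\CC)$ be a maximal compact subgroup, stable under conjugation in the real case. Then, respectively,
$$ \SH(BG)^\wedge_p[\tau^{-1}]\simeq(\Sp^K)^\wedge_p,\qquad
\SH(BG)^\wedge_p[t^{-1}]\simeq(\Sp^{K\rtimes C_2})^\wedge_p $$
(Example~\ref{ex:linear}). The formula in Theorem~\ref{thm:BS} also holds for all $\Gamma$ and all $E$ (Cor.~\ref{cor:borel}).

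The dependence on the group is governed by a statement which needs no completion. Let $B\in\SH(\RR)$ be the commutative algebra obtained by applying $\Sing$ to the $C_2$-sphere.

\begin{thm}[see Thm.~\ref{thm:base}]\label{thm:B}
For every $E\in\SH(\BB\Gamma)$ we have $\Sing\Be E\simeq q^*B\wedge E$, and Betti realization induces an equivalence
$$ \SH(\BB\Gamma)\otimes_{\SH(\RR)}\Sp^{C_2}\xrightarrow{\ \simeq\ }\Sp^\Gamma. $$
\end{thm}

On the other hand, the uncompleted functor $\Be$ is never a localization. We determine exactly where this fails.

\begin{thm}[see Thm.~\ref{thm:counit}]\label{thm:C}
For $Z\in\Sp^\Gamma$, the counit $\Be\Sing Z\to Z$ is an equivalence if and only if the restriction of $Z$ to $K$ is rationally trivial.
\end{thm}

Our last result says when $t$ need not be inverted. An object of $\SH(\BB\Gamma)$ is \emph{effective} if it lies in the localizing subcategory generated by the suspension spectra of smooth varieties. A virtual vector bundle $\xi$ on $\BB\Gamma$ is a virtual complex representation of $\Gamma$, semilinear through $\epsilon$. Its motivic sphere $\TT^\xi$ realizes to $S^\xi$.

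\begin{thm}[see Thm.~\ref{thm:range} and Prop.~\ref{prop:sharp}]\label{thm:D}
Suppose that $\dim\xi^H\le0$ for every closed subgroup $H\subset K$. Then for all effective $E$ and all $i$, Betti realization is an isomorphism
$$ [\Sigma^i\TT^\xi,E/p]_{\BB\Gamma}\xrightarrow{\ \cong\ }\pi^\Gamma_{i+\xi}(\Be E/p). $$
If the hypothesis on $\xi$ fails, then the conclusion fails for the sphere spectrum after restriction to some closed subgroup.
\end{thm}

The same comparison holds for the mod $p$ $E$-cohomology of a smooth $\Gamma$-variety, in all weights greater than or equal to the largest codimension of an orbit.

\subsection*{Relationship to earlier work}

For $\Gamma=e$ and $\Gamma=C_2$, Theorem~\ref{thm:B} is formal, and Theorem~\ref{thm:A} is in substance contained in the papers cited above. For $K\ne e$, the only earlier localization theorem known to us is the cellular one of \cite{AP}. That paper also describes the fiber at $\tau=0$, and \cite{ES,BEO} allow general base schemes. We pursue neither direction.

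For $\Gamma=e$, Theorem~\ref{thm:D} is due to Levine \cite{Lev}, and we use his result. For spheres over $\RR$ see \cite{HO,HO2,BHS}, and for $C_2$-equivariant Bredon motivic cohomology over $\CC$ see \cite{HVO,HVO2}. Corollary~\ref{cor:coloc} extends the full faithfulness theorems of Levine and Heller--Ormsby to all $\Gamma$, after $p$-completion.

Several of our methods are borrowed. The separate treatment of $\rho$-periodic and mod $\rho$ objects follows \cite{BS}, and the use of the slice tower follows \cite{Lev,BEO}. Motivic isotropy separation and geometric fixed points were developed for finite groups in \cite{GH,BaMack} and for diagonalizable groups in \cite{AP}; Section~\ref{sec:phi} adapts them to reductive gerbes. Equivariant realization functors appear in \cite{HVO,AP,Mag}.

What remains is to control varieties without fixed points. These are not built from orbits, and their stabilizers need not be reductive. We cut them into families of affine orbits, and then apply either descent or a dimension count on the base of each family.

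\subsection*{Organization of the paper}

Sections~\ref{sec:stacks}--\ref{sec:eff} are algebraic. Section~\ref{sec:stacks} recalls motivic spectra over stacks, Section~\ref{sec:gerbes} constructs the stratification, Section~\ref{sec:phi} treats geometric fixed points, and Section~\ref{sec:eff} proves that certain fixed point spectra are effective. Section~\ref{sec:betti} sets up Betti realization and states the comparison theorems which we quote. Section~\ref{sec:zero} proves a real form of Levine's theorem. The main theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:ex} gives examples.

\section{Motivic spectra over quotient stacks}\label{sec:stacks}

Reductive groups may be disconnected. Varieties are quasi-projective and may be reducible. An \emph{affine bundle} is a torsor under a vector bundle. We write $\map$ for mapping spectra and $D$ for duals. An object is \emph{$v$-periodic} if $v$ acts invertibly on it.

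\subsection*{Basic properties}

A \emph{stack} will mean a quotient $\cX=[X/G]$, where $G$ is reductive over $\RR$ and $X$ is an invariant subscheme of the projectivization of a representation. Hoyois' $\infty$-category $\SH(\cX)=\SH^G(X)$ receives a symmetric monoidal functor $U\mapsto U_+$ from smooth quasi-projective $\cX$-stacks. It is the universal presentably symmetric monoidal stable $\infty$-category in which $\emptyset$ becomes zero, Nisnevich squares become pushouts, affine bundles become equivalences, and the Thom spaces $\TT^V=V/(V-0)$ become invertible \cite[\S6]{Hoy}. Any morphism of stacks therefore induces an adjunction $f^*\dashv f_*$. We use the following facts from \cite[Thms.~1.1, 1.3, 1.5 and \S6]{Hoy}.

\begin{enumerate}
\item[(S1)] The objects $U_+\wedge\TT^{-V}$, with $V$ a representation of $G$, are compact generators. Hence every $f_*$ preserves colimits.
\item[(S2)] For $f:U\to\cX$ smooth and quasi-projective, $f^*$ has a left adjoint $f_\sharp$, which satisfies base change and the projection formula. We put $\Th_U(\xi)=f_\sharp\TT^\xi$ for a virtual bundle $\xi$ on $U$.
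\item[(S3)] Pullback along an affine bundle is fully faithful. The restrictions to a closed substack and to its complement are jointly conservative.
\item[(S4)] A smooth closed pair $Z\subset U$ with normal bundle $N$ gives a cofiber sequence $\Th_{U-Z}(\xi)\to\Th_U(\xi)\to\Th_Z(\xi+N)$.
\item[(S5)] If $U$ is smooth and projective, then $\Th_U(\xi)$ is dualizable, with dual $\Th_U(-\xi-TU)$.
\end{enumerate}

\subsection*{Augmented groups}

Fix an augmented group $\Gamma$, and give its closed subgroups the restricted augmentation. A \emph{$\Gamma$-variety} is a $\ul\Gamma$-quasi-projective real scheme $X$ with an equivariant map to $\Spec\CC$. We identify $X$ with the stack $[X/\ul\Gamma]$ over $\BB\Gamma$, so bundles on $X$ are equivariant by convention. A $C_2$-variety amounts to a real variety.

Let $X^\an$ be the space of complex points of $X$ as a $\CC$-scheme. It is a subspace of $\mathrm{Hom}_\RR(\Spec\CC,X)$, and it is preserved by the Lie group
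$$ \widehat\Gamma=\{(g,\epsilon(g))\}\subset\ul\Gamma(\CC)\rtimes C_2. $$
This group contains $\Gamma$ as a maximal compact subgroup. It contains the complexification $K_\CC$, which acts algebraically, with index at most $2$. For $x\in X^\an$, we write $\Stab(x)$ for its stabilizer in $K_\CC$.

\begin{exm}\label{ex:linear}
If $G$ is complex reductive with maximal compact subgroup $K$, then $BG=\BB K$. If $G$ is real reductive, choose a maximal compact subgroup $K\rtimes C_2$ of $G(\CC)\rtimes C_2$. The subgroup $C_2$ gives a real point of the gerbe $\BB(K\rtimes C_2)$. Its automorphism group is the real form of $K_\CC$ whose conjugation extends the action of $C_2$ on $K$. This form is $G$, so $BG=\BB(K\rtimes C_2)$.

A general linear algebraic group has a Levi decomposition $G=L\ltimes U$, and $BG=[(GL_n/G)/GL_n]$ is a stack in our sense. The derived series of $U$ factors $BL\to BG$ into affine bundles, and this map has a retraction. So $\SH(BG)\to\SH(BL)$ is fully faithful and essentially surjective.
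\end{exm}

\subsection*{Projective generators}

The next lemma is a standard consequence of resolution of singularities.

\begin{lem}\label{lem:proj}
Let $X$ be a smooth $\Gamma$-variety of pure dimension, and $\xi$ a virtual bundle of constant rank on $X$. Then $\Th_X(\xi)$ lies in the thick subcategory generated by the $\Th_P(\xi')$ with $P$ smooth projective and $\dim P+\rk\xi'=\dim X+\rk\xi$. If $\xi$ is a vector bundle, only vector bundles $\xi'$ are needed.
\end{lem}

\begin{proof}
Choose an equivariant projective closure $\overline X$. After a twist by a power of $\mathcal O(1)$, any vector bundle on $X$ is a quotient of the bundle associated to a representation. It then defines an equivariant map to a Grassmannian, and it extends over the closure of the graph. So we may assume that $\xi$ extends to $\overline X$. By equivariant resolution \cite[3.9.1, 3.36]{Kol}, we may also assume that $\overline X$ is smooth.

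Stratify $\overline X-X$ by smooth invariant subvarieties $Z$ of pure dimension. By (S4), the cofiber of $\Th_X(\xi)\to\Th_{\overline X}(\xi)$ is a finite extension of the objects $\Th_Z(\xi+N_Z)$. Induct on $\dim X$.
\end{proof}

\begin{cor}\label{cor:proj}
\leavevmode
\begin{enumerate}
\item Compact objects of $\SH(\BB\Gamma)$ are dualizable.
\item The effective objects are generated by the $P_+$ with $P$ smooth projective.
\item If $Y$ is a smooth connected real variety and $\rk\theta\ge\dim Y$, then $D\Th_Y(-\theta)\in\SH(\RR)$ is effective.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from (S1) and (S5), and part (2) from $\Th_P(V)\simeq\PP(V\oplus1)/\PP(V)$. In part (3), the dual is built from objects $\Th_P(-\xi'-TP)$ with $\rk(-\xi'-TP)\ge0$. These are effective because bundles on a real variety are Zariski locally trivial.
\end{proof}

By (1), a monoidal adjunction with source $\SH(\BB\Gamma)$ satisfies the projection formula whenever its right adjoint preserves colimits. We use this without further comment.

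\section{Stratification by gerbes}\label{sec:gerbes}

\begin{dfn}
A \emph{reductive gerbe} with \emph{band} $H$ is a morphism
$$ \pi:\cG=[S/\ul\Gamma]\to Y, $$
where $S$ is a smooth affine $\Gamma$-variety, $Y$ is a smooth connected affine real variety, and $H\subset K_\CC$ is a reductive subgroup. We require that there be an \'etale surjection $Y'\to Y$ from a complex variety, and an isomorphism $\cG\times_YY'\cong Y'\times_\CC BH$ compatible with the maps to $Y'$ and to $\BB\Gamma$.
\end{dfn}

The basic example is $\BB\Gamma\to\BB(\Gamma/K)=\Spec k$, with band $K_\CC$. Here $k=\RR$ if $\epsilon$ is surjective, and $k=\CC$ otherwise. In general the map $\cG\to\Spec k$ makes $Y$ a $k$-variety, and the fibers of $S\to Y_\CC:=Y\times_k\CC$ are the $K_\CC$-orbits.

\begin{lem}\label{lem:levi}
Let $G$ be a linear algebraic group over a field $L$ of characteristic zero, and let $O$ be a geometrically homogeneous $G$-variety. There is a composite of equivariant affine bundles $\widetilde O\to O$ such that $\widetilde O$ is geometrically homogeneous with reductive stabilizers.
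\end{lem}

\begin{proof}
Write $O_{\bar L}=G_{\bar L}/H$, and suppose that the unipotent radical $U$ of $H$ is nontrivial. If $W$ is a simple equivariant bundle on $O$, then its $U$-invariants descend to a nonzero subbundle, so $U$ acts trivially on $W$. But $U$ acts nontrivially on a faithful representation of $G$. Hence the category of equivariant bundles is not semisimple, and $H^1([O/G],W)\ne0$ for some simple $W$.

Let $A\to O$ be a nontrivial $W$-torsor. It remains nontrivial over $\bar L$, so $H$ has no fixed point on the fiber of $A$. The group $U$ acts on this fiber by translations. The action is nontrivial, since otherwise the reductive group $H/U$ would fix a point. The translations which occur descend to a nonzero subbundle of $W$, which must be $W$ itself. Thus $A$ is geometrically homogeneous, with stabilizers of smaller dimension. Now repeat.
\end{proof}

\begin{prop}\label{prop:strat}
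Every $\Gamma$-variety has a finite filtration by invariant closed subsets whose reduced strata $S$ have the following property. The variety $S$ is smooth, $[S/\ul\Gamma]$ is a gerbe over a variety $Y$, and there is a composite of affine bundles $\widetilde S\to S$ such that $[\widetilde S/\ul\Gamma]\to Y$ is a reductive gerbe.
\end{prop}

\begin{proof}
By Noetherian induction it suffices to find one nonempty invariant open $S$ of this kind in a nonempty reduced $\Gamma$-variety. Some dense open substack is a gerbe over an algebraic space $Y$ \cite[Tag 06RC]{Stacks}. After shrinking, $Y$ is a smooth connected affine variety, and then $S$ is smooth.

Apply Lemma~\ref{lem:levi} to the generic fiber of $S\to Y$. The resulting homogeneous variety is affine, as its stabilizers are reductive. After shrinking $Y$ again, the affine bundles spread out to $\widetilde S\to S$, where $\widetilde S$ is affine and $[\widetilde S/\ul\Gamma]\to Y$ is a gerbe.

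Finally, apply Luna's slice theorem \cite{Luna} to the action of $K_\CC$ on $\widetilde S$, at a point with stabilizer $H$. The tangent space of the slice is a tangent space of $Y_\CC$, on which $H$ acts trivially. So $H$ acts trivially on a connected slice $Y'$. The theorem then says that $Y'\to Y_\CC$ is \'etale and that $\widetilde S\times_{Y_\CC}Y'\cong Y'\times K_\CC/H$. Shrink $Y$ into the image of $Y'$.
\end{proof}

\section{Geometric fixed points}\label{sec:phi}

Throughout this section $\pi:\cG=[S/\ul\Gamma]\to Y$ is a reductive gerbe with band $H$.

\subsection*{Fixed points of varieties}

For $X$ smooth and quasi-projective over $\cG$, let $\Phi X$ be the functor on $Y$-schemes
$$ U\mapsto\mathrm{Hom}_\cG(U\times_Y\cG,X). $$
\'Etale locally on $Y$, this is the $H$-fixed locus of a smooth scheme with $H$-action. Since $H$ is linearly reductive, $\Phi X$ is a smooth algebraic space over $Y$, and $\pi^*\Phi X\to X$ is a closed immersion. For the same reason $\Phi$ preserves products, immersions, smooth maps, Nisnevich squares and affine bundles. The space $\Phi\PP(V)$ is \'etale locally a disjoint union of projective spaces, so it is proper with relatively ample anticanonical bundle. Hence every $\Phi X$ is a quasi-projective scheme.

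A vector bundle on $\cG$ splits as $V=\pi^*\Phi V\oplus V'$, where $V'$ is \emph{moving}, that is, $\Phi V'=0$. Also $\Phi(V-0)=\Phi V-0$. The universal property now gives a symmetric monoidal left adjoint
$$ \Phi:\SH(\cG)\to\SH(Y),\qquad \Phi\pi^*\simeq\mathrm{id},\qquad\Phi\TT^V\simeq\TT^{\Phi V}. $$

For a closed subgroup $\Lambda\subset\Gamma$ and a smooth $\Gamma$-variety $X$, let $\Phi_\Lambda X$ denote $\Phi$ of the restriction of $X$ to the gerbe $\BB\Lambda$. Since $\Lambda$ is Zariski dense in $\ul\Lambda$,
\begin{equation}\label{eq:fixed}
(X^\an)^\Lambda=\begin{cases}(\Phi_\Lambda X)(\CC),&\Lambda\subset K,\\(\Phi_\Lambda X)(\RR),&\Lambda\not\subset K.\end{cases}
\end{equation}

\subsection*{Isotropy separation}

As $S$ is affine, each vector bundle on $\cG$ is a summand of one which comes from a representation of $\ul\Gamma$. List the isomorphism classes of representations so that each occurs infinitely often, and let $V_n$ be the moving part of the sum of the first $n$. Put $\tE=\colim_n\TT^{V_n}$, so that there is a cofiber sequence
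\begin{equation}\label{eq:sep}
\colim_n\,(V_n-0)_+\to\one\to\tE.
\end{equation}
The zero section $\one\to\TT^V$ is null over $V-0$. If $V$ is moving, it is a summand of infinitely many $V_{n+1}/V_n$, and hence $\tE\wedge(V-0)_+=0$. It follows that $\tE$ is an idempotent algebra.

\begin{prop}\label{prop:phi}
The functor $\tE\wedge\pi^*(-)$ is an equivalence from $\SH(Y)$ to the $\tE$-modules in $\SH(\cG)$, with inverse $\Phi$. In particular, $\pi_*(\tE\wedge E)\simeq\Phi E$ for all $E$.
\end{prop}

\begin{proof}
We have $\Phi\tE=\one$ and $\Phi\pi^*\simeq\mathrm{id}$. By the universal property of $\SH(\cG)$, it remains to show that $\tE\wedge(-)$ inverts $Z_+\to X_+$, where $X$ is smooth and $Z=\pi^*\Phi X$. By Jouanolou's trick \cite[Prop.~2.20]{Hoy}, we may assume that $X$ is affine.

Embed $X$ in a vector bundle over $\cG$, and project to its moving part $V$. This maps $X-Z$ to $V-0$. So $(X-Z)_+$ is a retract of $(X-Z)_+\wedge(V-0)_+$, and it is killed by $\tE$. The same argument applies to $N-0$, where $N$ is the normal bundle of $Z$. In
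$$ Z_+\to X_+\to X/(X-Z)\simeq N/(N-0), $$
the composite is the zero section. Thus $\tE\wedge(-)$ inverts both the second map and the composite, and so it inverts the first map.

The last assertion holds because $\pi_*$, restricted to $\tE$-modules, is right adjoint to $\tE\wedge\pi^*(-)$.
\end{proof}

\subsection*{Real points of the base}

\begin{lem}\label{lem:realcover}
Suppose that $\epsilon$ is surjective and $H\ne K_\CC$. There are finitely many proper closed subgroups $\Lambda\subset\Gamma$, and smooth maps of varieties $Y_\Lambda\to Y$ which are jointly surjective on real points, such that $\cG\times_YY_\Lambda\to\BB\Gamma$ factors through $\BB\Lambda$.
\end{lem}

\begin{proof}
Consider the isotropy groups $\Lambda=\Gamma_x$ of points $x\in S^\an$ for which
\begin{equation}\label{eq:good}
\Lambda\not\subset K\qquad\text{and}\qquad(\Lambda\cap K)_\CC=\Stab(x).
\end{equation}
They are proper subgroups. They form finitely many conjugacy classes, because $S^\an$ embeds in a finite dimensional representation of $\Gamma$. For one $\Lambda$ in each class, put $Y_\Lambda=\Phi_\Lambda S$.

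The map $Y_\Lambda\to Y$ is smooth, since over $\CC$ it is obtained from the smooth map $S\to Y_\CC$ by taking $(\Lambda\cap K)_\CC$-fixed points. The evaluation map
$$ Y_\Lambda\times_\RR\BB\Lambda\to Y_\Lambda\times_Y\cG $$
is a representable morphism of gerbes over $Y_\Lambda$. The stabilizers on the two sides have the same dimension and the same number of components, so it is an isomorphism.

Let $y\in Y(\RR)$. The fiber of $S^\an$ over $y$ is a single $K_\CC$-orbit, and it is stable under $\widehat\Gamma$. For $x$ in this fiber, the stabilizer $\widehat\Gamma_x$ is therefore an extension of $C_2$ by $\Stab(x)$. Choose a maximal compact subgroup $\Lambda\subset\widehat\Gamma_x$. Every compact subgroup of $\widehat\Gamma$ is conjugate into $\Gamma$, so after moving $x$ in the fiber we have $\Lambda=\Gamma_x$. Now $\Lambda$ meets every component of $\widehat\Gamma_x$, and $\Lambda\cap K$ is maximal compact in the reductive group $\Stab(x)$. Hence (\ref{eq:good}) holds. By (\ref{eq:fixed}), a $\Gamma$-translate of $x$ is a real point over $y$ of one of the chosen varieties.
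\end{proof}

\section{Effectivity of fixed points}\label{sec:eff}

For a smooth $\Gamma$-variety $X$ and a virtual bundle $\theta$ on $X$, put
$$ R(X,\theta)=q_*D\Th_X(-\theta)\in\SH(\RR). $$
This is the pushforward of $\TT^\theta$ along $[X/\ul\Gamma]\to\Spec\RR$. For $x\in X^\an$, let $N_x$ be the normal space at $x$ of the orbit $K_\CC x$. It is a representation of $\Stab(x)$.

\begin{dfn}
The virtual bundle $\theta$ is \emph{admissible} if $\dim\theta_x^H\ge\dim N_x^H$ for every $x\in X^\an$ and every reductive subgroup $H\subset\Stab(x)$.
\end{dfn}

If $f:X'\to X$ is smooth with relative tangent bundle $T_f$, there are exact sequences $T_{f,x'}\to N_{x'}\to N_{f(x')}\to0$. Hence
\begin{equation}\label{eq:adm}
\theta\text{ admissible}\ \Longrightarrow\ f^*\theta+T_f\text{ admissible}.
\end{equation}

\begin{prop}\label{prop:eff}
If $\theta$ is admissible, then $R(X,\theta)$ is effective.
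\end{prop}

\begin{proof}
Stratify $X$ as in Proposition~\ref{prop:strat}. By (S4), $R(X,\theta)$ is a finite extension of the objects $R(S,\theta-N_{S/X})$. The normal space of an orbit in $X$ is an extension of $N_{S/X}$ by its normal space in $S$, so $\theta'=\theta-N_{S/X}$ is admissible on $S$. By (S3), $R(S,\theta')\simeq R(\widetilde S,\theta')$. The pullback of $\theta'$ to $\widetilde S$ is admissible, because in both $S$ and $\widetilde S$ the normal spaces of orbits are trivial of dimension $\dim Y$. Thus the assertion for $X$ follows from the assertion for reductive gerbes whose bands embed in stabilizers of $X$.

Now let $[S/\ul\Gamma]\to Y$ be a reductive gerbe with band $H$, and let $\theta$ be admissible on $S$. We induct on $(\dim H,|\pi_0H|)$, ordered lexicographically. Dualizing $(V-0)_+\to\one\to\TT^V$ shows that the cofiber of $\one\to\TT^V$ is $\TT^V\wedge D(V-0)_+$. This gives cofiber sequences
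\begin{equation}\label{eq:R}
R(S,\theta)\to R(S,\theta+V_n)\to R(V_n-0,\theta+V_n).
\end{equation}
The stabilizers of $V_n-0$ are proper subgroups of those of $S$. So the third term is effective, by (\ref{eq:adm}), the first paragraph and induction. Proposition~\ref{prop:phi} gives
\begin{equation}\label{eq:Rinf}
\colim_nR(S,\theta+V_n)\simeq D\Th_Y(-\Phi\theta).
\end{equation}
Admissibility gives $\rk\Phi\theta\ge\dim Y$, so this colimit is effective by Corollary~\ref{cor:proj}(3). Hence $R(S,\theta)$ is effective.
\end{proof}

\section{Background on Betti realization}\label{sec:betti}

\subsection*{Equivariant Betti realization}

The functor $X\mapsto X^\an$ from smooth $\Gamma$-varieties to $\Gamma$-spaces preserves products. By (\ref{eq:fixed}) and the corresponding facts for real and complex points, it takes Nisnevich squares to homotopy pushouts and affine bundles to equivalences. It takes Thom spaces to representation spheres. It therefore induces a symmetric monoidal left adjoint
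$$ \Be:\SH(\BB\Gamma)\to\Sp^\Gamma, $$
which commutes with pullback along homomorphisms of augmented groups. Let $\Sing$ be its right adjoint, and put $B_\Gamma=\Sing S^0$ and $B=B_{C_2}$. The map $\Be q^*B\simeq\epsilon^*\Be B\to S^0$ is adjoint to a map of commutative algebras
$$ \phi_\Gamma:q^*B\to B_\Gamma. $$

\begin{lem}\label{lem:sing}
\leavevmode
\begin{enumerate}
\item $\Sing$ preserves colimits. Hence $\Sing\Be E\simeq B_\Gamma\wedge E$.
\item For a closed subgroup $\Lambda$ and $i:\BB\Lambda\to\BB\Gamma$, the canonical maps $\Ind_\Lambda^\Gamma\Be\to\Be i_\sharp$ and $i^*\Sing\to\Sing\Res^\Gamma_\Lambda$ are equivalences. In particular, $i^*\phi_\Gamma\simeq\phi_\Lambda$.
\item $\Sing$ is conservative, and it identifies $\Sp^\Gamma$ with $\Mod_{\SH(\BB\Gamma)}(B_\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Compact objects are dualizable, and dualizable $\Gamma$-spectra are compact. So $\Be$ preserves compact objects.

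(2) The second map is obtained from the first by passing to right adjoints. By (S1) and (S2), it suffices to check the first on $X_+$, for $X$ a smooth $\Lambda$-variety. There it is induced by
$$ \Gamma\times_\Lambda X^\an\to\widehat\Gamma\times_{\widehat\Lambda}X^\an. $$
Let $\mathfrak m$ be the orthogonal complement of $\mathrm{Lie}\,\Lambda$ in $\mathrm{Lie}\,\Gamma$, for the trace form of a faithful unitary representation. Mostow's decomposition \cite{Mos}, applied to $\Lambda\cap K\subset K$, shows that
$$ \Gamma\times_\Lambda(\sqrt{-1}\,\mathfrak m\times\widehat\Lambda)\to\widehat\Gamma,\qquad(\gamma,v,l)\mapsto\gamma\exp(v)\,l $$
is a diffeomorphism. So our map is the zero section of the $\Gamma$-vector bundle $\Gamma\times_\Lambda(\sqrt{-1}\,\mathfrak m\times X^\an)$, and it is an equivalence.

(3) By (2), the generators $\Gamma/\Lambda_+$ lie in the image of $\Be$, so $\Sing$ is conservative. The monoidal Barr--Beck theorem \cite[5.29]{MNN} now applies.
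\end{proof}

\subsection*{Comparison theorems}

We quote four results.

\begin{thm}[Bachmann \cite{BaRet}]\label{thm:ret}
For a real variety $Y$, the $\rho$-periodic objects of $\SH(Y)$ are equivalent to hypercomplete sheaves of spectra on the real spectrum of $Y$, compatibly with pullback. For $Y=\Spec\RR$ the equivalence is $\Phi^{C_2}\Be$. In particular, $\one[\rho^{-1}]\simeq B[\rho^{-1}]$.
\end{thm}

\begin{thm}[Ayoub {\cite[\S\S1--2, Thm.~3.19]{Ay}}]\label{thm:ayoub}
For a complex variety $g:Y\to\Spec\CC$, analytification induces a symmetric monoidal left adjoint $\Be_Y$ from $\SH(Y)$ to hypercomplete sheaves of spectra on $Y^\an$. If $A$ is compact, then $\Be g_*A\simeq R\Gamma(Y^\an,\Be_YA)$.
\end{thm}

\begin{thm}[Levine \cite{Lev}]\label{thm:levine}
If $E\in\SH(\CC)$ is effective, then $\map(\one,E/p)\to\Be E/p$ is an equivalence.
\end{thm}

\begin{thm}[{\cite[Cor.~5.13]{BEO}, \cite[Prop.~5.2]{BH}}]\label{thm:slice}
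Let $E\in\SH(\RR)$ be connective for the homotopy $t$-structure, and let $f_nE$ be its $n$-effective cover. Then $E\to\lim_nE/f_nE$ is an equivalence modulo $(p,\rho)$.
\end{thm}

\subsection*{A descent lemma}

\begin{lem}\label{lem:descent}
Let $f:Y'\to Y$ be a smooth map of smooth real varieties, and let $F\in\SH(Y)$ satisfy $f^*F=0$. Then $F=0$ in each of the following cases.
\begin{enumerate}
\item $Y$ is a complex variety, $f$ is \'etale and surjective, and $F$ is a module over the pullback $B_Y$ of $B$.
\item $f$ is surjective on real points, and $F$ is $\rho$-periodic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $J$ be the cofiber of $Y'_+\to\one$. Since $F\wedge Y'_+=0$, the maps $F\to F\wedge J^{\wedge n}$ are equivalences. Lemma~\ref{lem:sing}(2) gives $B_Y\simeq g^*B_e$, where $g:Y\to\Spec\CC$. By Theorem~\ref{thm:ayoub},
$$ [\one,B_Y\wedge J^{\wedge n}]_Y\cong[\one,B_e\wedge g_*J^{\wedge n}]_\CC\cong\pi_0R\Gamma(Y^\an,\Be_YJ^{\wedge n}). $$
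The stalks of $\Be_YJ$ are wedges of circles, so those of $\Be_YJ^{\wedge n}$ are $n$-connective. The group therefore vanishes for $n>2\dim Y$. For such $n$, the map $B_Y\to B_Y\wedge J^{\wedge n}$ is null as a map of $B_Y$-modules. So the equivalence $F\to F\wedge J^{\wedge n}$ is null.

(2) The image of $f$ on real spectra is constructible by the Tarski--Seidenberg theorem. A nonempty constructible set contains a real point by the Artin--Lang theorem. Hence $f$ is surjective on real spectra, and Theorem~\ref{thm:ret} applies.
\end{proof}

\section{Weight zero over the real numbers}\label{sec:zero}

For $E\in\SH(\RR)$, let $\Theta(E)$ be the fiber of the realization map
$$ \map(\one,E/p)\to\map(\one,B\wedge E/p)\simeq(\Be E/p)^{C_2}. $$
The functor $\Theta$ preserves colimits.

\begin{thm}\label{thm:zero}
If $E\in\SH(\RR)$ is effective, then $\Theta(E)=0$.
\end{thm}

\begin{proof}
Let $M$ be the cofiber of $\rho:\one\to\GG_m$, and let $\mathcal K$ be the localizing subcategory of effective $E$ with $\Theta(E\wedge M)=0$. It suffices to show that $\mathcal K$ contains every effective object. Indeed, we then have
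$$ \Theta(E)\simeq\colim_n\Theta(E\wedge\GG_m^{\wedge n})\simeq\Theta(E[\rho^{-1}]), $$
which vanishes by Theorem~\ref{thm:ret}.

We first reformulate membership in $\mathcal K$. Let $E$ be effective, and put $F=E\wedge M/p$. Since $\Be M\simeq\Sigma C_{2+}$, the fixed points of $\Be F$ agree with its homotopy fixed points. Its underlying spectrum is $\map(\Spec\CC_+,F)$ by Theorem~\ref{thm:levine}. So $E\in\mathcal K$ if and only if the descent map
\begin{equation}\label{eq:galois}
\map(\one,F)\to\map(\Spec\CC_+,F)^{hC_2}
\end{equation}
is an equivalence.

Next take $E=H\ZZ\wedge P_+$, with $P$ smooth and projective of pure dimension $d$. By Poincar\'e duality, the value of $F$ on $\Spec k$, for $k=\RR$ or $\CC$, is a shift of the cofiber of
\begin{equation}\label{eq:rho}
\rho:R\Gamma(P_k,\ZZ/p(d))\to R\Gamma(P_k,\ZZ/p(d+1))[1].
\end{equation}
For $p$ odd, both terms satisfy descent along $\CC/\RR$ by transfers. For $p=2$, we show that the cofiber agrees with its \'etale analog, which satisfies descent.

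Let $\alpha$ be the map from the \'etale to the Zariski site of $P_k$. Voevodsky's theorem \cite[Thm.~6.1]{V} states that $\ZZ/2(j)\simeq\tau^{\le j}R\alpha_*\ZZ/2$. So it suffices to show that
$$ \rho:R^i\alpha_*\ZZ/2\to R^{i+1}\alpha_*\ZZ/2 $$
is an isomorphism for $i>d$. For an affine open $U\subset P_k$, there is an exact sequence in mod $2$ \'etale cohomology
$$ H^i(U\times_\RR\CC)\to H^i(U)\xrightarrow{\rho}H^{i+1}(U)\to H^{i+1}(U\times_\RR\CC). $$
The outer terms vanish for $i>d$ by Artin's vanishing theorem. Hence $H\ZZ\wedge P_+\in\mathcal K$.

By Corollary~\ref{cor:proj}(2), $H\ZZ\wedge E\in\mathcal K$ for every effective $E$. The slices of an effective spectrum are effective modules over $s_0\one\simeq H\ZZ$ \cite{V0,Pel}. They are retracts of objects of this form, and so they lie in $\mathcal K$. Therefore $X_+/f_nX_+\in\mathcal K$ for every smooth $X$ and every $n\ge0$. The class of $F$ for which (\ref{eq:galois}) is an equivalence is closed under limits, so Theorem~\ref{thm:slice} gives $X_+\in\mathcal K$.
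\end{proof}

\subsection*{The element $t$}

Let $S^\CC$ be the cofiber of $\Spec\CC_+\to\one$. It is invertible \cite[Prop.~1.1]{Hu}. Its inverse is the fiber of $\one\to\Spec\CC_+$, which is effective. Hence
$$ \LL:=\GG_m\wedge(S^\CC)^{-1} $$
is $1$-effective, and $\Be\LL\simeq S^0$. Theorem~\ref{thm:zero} gives $[\one,\LL^\wedge_p]\cong\pi_0^{C_2}(S^0)^\wedge_p$. We define $t$ to be the class which realizes to $1$. This property identifies it with the element constructed in \cite{BHS}.

\begin{lem}\label{lem:tel}
Let $A\in\SH(\RR)$ be compact, and let $I$ be invertible and $1$-effective. Let $v:A\to I\wedge A$ be a map in $\SH(\RR)^\wedge_p$ whose $p$-completed realization is an equivalence. Then the maps
$$ A[v^{-1}]\to B\wedge A[v^{-1}]\leftarrow B\wedge A $$
are equivalences in $\SH(\RR)^\wedge_p$.
\end{lem}

\begin{proof}
The right map is an equivalence because $B\wedge v\simeq\Sing\Be v$. If $P$ is compact, then $DP\wedge I^{\wedge n}\wedge A$ is effective for large $n$. By Theorem~\ref{thm:zero}, $\map(P,-/p)$ therefore inverts the left map.
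\end{proof}

\section{The equivariant-motivic comparison}\label{sec:main}

\subsection*{Betti realization as a base change}

\begin{thm}\label{thm:base}
The map $\phi_\Gamma:q^*B\to B_\Gamma$ is an equivalence. Consequently $\Sing\Be E\simeq q^*B\wedge E$, and
$$ \Sp^\Gamma\simeq\Mod_{\SH(\BB\Gamma)}(q^*B)\simeq\SH(\BB\Gamma)\otimes_{\SH(\RR)}\Sp^{C_2}. $$
\end{thm}

\begin{proof}
The consequences follow from Lemma~\ref{lem:sing}. The first assertion is clear for $C_2$, and it follows for $e$ by restriction. Closed subgroups satisfy the descending chain condition, so we may assume it for all proper closed subgroups of $\Gamma$. Let $C$ be the cofiber of $\phi_\Gamma$. It is a $q^*B$-module, and
\begin{equation}\label{eq:ind}
C|_{\BB\Lambda}=0\quad\text{for every proper closed }\Lambda\subset\Gamma.
\end{equation}
Form $V_n$ and $\tE$ for the gerbe $\BB\Gamma\to\Spec k$. By (\ref{eq:sep}), it suffices to prove that $\tE\wedge C=0$ and that $C$ vanishes over each $V_n-0$.

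\emph{Step 1: $\tE\wedge C=0$.} If $\Lambda\supset K$, then $(V_n^\an)^\Lambda=0$. Otherwise, choose an orthogonal representation $W$ of $\Gamma$ and a vector with isotropy group $\Lambda$. The projection of this vector to $(W^K)^\perp$ is nonzero and $\Lambda$-fixed, and $(W^K)^\perp\otimes\CC$ is a moving bundle. So the dimension of $(V_n^\an)^\Lambda$ tends to infinity. Thus $\Be\tE$ is the idempotent $\widetilde E\mathcal F$ of the family $\mathcal F$ of subgroups which do not contain $K$. We obtain a commutative square
$$
\xymatrix{
\SH(k)\ar[r]\ar[d]_{\Be}&\Mod_{\SH(\BB\Gamma)}(\tE)\ar[d]^{\Be}\\
\Sp^{\Gamma/K}\ar[r]&\Mod_{\Sp^\Gamma}(\widetilde E\mathcal F).
}
$$
The top arrow is an equivalence by Proposition~\ref{prop:phi}, and the bottom arrow is one by \cite[\S II.9]{LMS}. The square therefore still commutes when $\Be$ is replaced by $\Sing$. Evaluate on the unit, and use that $\phi_{\Gamma/K}$ is an equivalence. We find that
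$$ \tE\wedge q^*B\to\tE\wedge B_\Gamma\simeq\Sing\widetilde E\mathcal F $$
is an equivalence.

\emph{Step 2: $C$ vanishes over $V_n-0$.} The stabilizers of $V_n-0$ are proper subgroups of $K_\CC$. By Proposition~\ref{prop:strat} and (S3), it suffices to show that the pullback $C_\cG$ is zero for every reductive gerbe $\pi:\cG\to Y$ with band $H\ne K_\CC$. This will follow from the vanishing of the $B_Y$-module
$$ F=\pi_*\ul{\mathrm{Hom}}(C_\cG,C_\cG)\in\SH(Y). $$
Suppose that $f:Y'\to Y$ is smooth and that $\cG\times_YY'\to\BB\Gamma$ factors through $\BB\Lambda$, with $\Lambda$ proper. Then $f^*F=0$, by (S2) and (\ref{eq:ind}).

If $\epsilon$ is trivial, then $Y$ is a complex variety. The band $H$ is conjugate to $\Lambda_\CC$ for a proper closed subgroup $\Lambda\subset K$. So $F$ vanishes on an \'etale cover which trivializes the gerbe, and $F=0$ by Lemma~\ref{lem:descent}(1).

If $\epsilon$ is surjective, then (\ref{eq:ind}) applies to $K$, and gives $C\wedge q^*\Spec\CC_+=0$. For the cofiber $M$ of $\rho$ we have
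$$ B\wedge M\simeq\Sing(\Sigma C_{2+})\simeq\Sigma B\wedge\Spec\CC_+. $$
As $C$ is a retract of $C\wedge q^*B$, it follows that $C\wedge q^*M=0$. Hence $C$ and $F$ are $\rho$-periodic. Now $F=0$ by Lemmas~\ref{lem:realcover} and~\ref{lem:descent}(2).
\end{proof}

\subsection*{Betti realization as a localization}

In this subsection, realizations, smash products and telescopes are $p$-completed, and we omit $q^*$ from the notation.

\begin{thm}\label{thm:loc}
The functor $\Sing:(\Sp^\Gamma)^\wedge_p\to\SH(\BB\Gamma)^\wedge_p$ is fully faithful. Its essential image consists of the $t$-periodic objects, and $\Sing\Be E\simeq E[t^{-1}]$ for every $E$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:base}, the unit of the adjunction is $E\to B\wedge E$. Apply Lemma~\ref{lem:tel} with $A=\one$ and $v=t$. It shows that $B\wedge E\simeq E[t^{-1}]$, and that the unit is an equivalence when $E$ is $t$-periodic. Every $\Sing Z$ is $t$-periodic, since $\Be t$ is an equivalence. By the triangle identity, $\Sing$ inverts the counit at $Z$. As $\Sing$ is conservative, the counit is an equivalence.
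\end{proof}

Behrens and Shah \cite[\S7]{BS} construct self maps $\tau_N:\Sigma^{0,-N}C(\rho^n)\to C(\rho^n)$, with $N>0$ depending on $n$, which realize to equivalences.

\begin{cor}\label{cor:borel}
For every $E\in\SH(\BB\Gamma)^\wedge_p$ we have
$$ E\wedge C(\rho^n)[\tau_N^{-1}]\simeq\Sing(\Be E\wedge C(a^n)). $$
Use these equivalences to form the limit $E^\wedge_\rho[\tau^{-1}]$ over $n$, as in \cite{BS}. Then for every virtual bundle $\xi$ on $\BB\Gamma$,
$$ [\Sigma^i\TT^\xi,E^\wedge_\rho[\tau^{-1}]]\cong\pi^\Gamma_{i+\xi}F(\epsilon^*EC_{2+},\Be E). $$
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:tel} to $\tau_N$, and use Theorem~\ref{thm:base}. The functor $\Sing$ preserves limits, and $a$-completion is $F(\epsilon^*EC_{2+},-)$.
\end{proof}

\begin{rmk}
This recovers all of Theorem~\ref{thm:BS}. For $Z\in\Sp^{C_2}$, the spectrum $Z/p$ is built from $C(a)/p$ and $S^0/p[a^{-1}]$. The functor $\Sing$ takes these to the cellular spectra $C(\rho)/p[\tau^{-1}]$ and $\one/p[\rho^{-1}]$. So $\Sing Z$ agrees $p$-adically with its cellularization.
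\end{rmk}

\subsection*{The integral counit}

\begin{thm}\label{thm:counit}
For $Z\in\Sp^\Gamma$, the counit $\Be\Sing Z\to Z$ is an equivalence if and only if $\Res^\Gamma_KZ_\QQ=0$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:loc}, the counit is an equivalence modulo every prime. As $\Be$ and $\Sing$ preserve colimits, we may assume that $Z$ is rational.

If $\Res^\Gamma_KZ=0$, then $Z$ is $a$-periodic, so $\Sing Z$ is $\rho$-periodic. The unit at $\Sing Z$ is then an equivalence, by Theorems~\ref{thm:ret} and~\ref{thm:base}. As before, it follows that the counit at $Z$ is an equivalence.

Conversely, suppose that the counit at $Z$ is an equivalence, and let $H\subset K$ be closed. By Lemma~\ref{lem:sing}(2) and the projection formula, the counit is also an equivalence at the $H$-spectrum $\widetilde E\mathcal F\wedge\Res^\Gamma_HZ$, where $\mathcal F$ is the family of proper subgroups of $H$. The square in Step~1, for the group $H$, identifies this map with the counit over $\CC$ at $\Phi^HZ$. That counit is
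$$ \Be(B_e)\wedge\Phi^HZ\to\Phi^HZ, $$
obtained by smashing $\Phi^HZ$ with $\Be(B_e)\to S^0$. Now $\Be(B_e)_\QQ$ is Ayoub's motivic Hopf algebra of $\CC$ \cite{AyHopf}. Its $\pi_0$ is the coordinate ring of Nori's motivic Galois group \cite{CG}, which surjects onto $\GG_m$. So the fiber of $\Be(B_e)\to S^0$ is rationally nonzero, and $\Phi^HZ=0$. Geometric fixed points are jointly conservative, whence $\Res^\Gamma_KZ=0$.
\end{proof}

\subsection*{The comparison range}

\begin{thm}\label{thm:range}
Let $E\in\SH(\BB\Gamma)$ be effective, and let $\theta$ be an admissible virtual bundle on a smooth $\Gamma$-variety $X$. Then Betti realization is an equivalence
$$ \map(\Th_X(-\theta),E/p)\xrightarrow{\ \simeq\ }\map(\Be\Th_X(-\theta),\Be E/p). $$
This applies in particular in the following two cases.
\begin{enumerate}
\item $X$ is a point and $\theta=-\xi$, where $\dim\xi^H\le0$ for all closed $H\subset K$.
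\item $\theta$ is trivial of rank $j$, and every $K_\CC$-orbit in $X$ has codimension at most $j$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $F=q_*(D\Th_X(-\theta)\wedge E)$. By Theorem~\ref{thm:base} and the projection formula for $q$, the fiber of the map is $\Theta(F)$. By Theorem~\ref{thm:zero}, it suffices to show that $F$ is effective. Since $q_*$ preserves colimits, we may take $E=P_+$ with $P$ smooth and projective. Then (S5) gives
$$ F\simeq R(X\times P,\theta+TP), $$
which is effective by (\ref{eq:adm}) and Proposition~\ref{prop:eff}.

In case (2), admissibility is immediate. In case (1), it holds because every reductive subgroup of $K_\CC$ is conjugate to the complexification of a closed subgroup of $K$.
\end{proof}

\begin{prop}\label{prop:sharp}
Let $H\subset K$ be minimal among the closed subgroups with $\dim\xi^H>0$. Then for every $p$ there is an $i$ such that
$$ [\Sigma^i\TT^\xi,\one/p]_{\BB H}\to\pi^H_{i+\xi}(S^0/p) $$
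is not an isomorphism.
\end{prop}

\begin{proof}
We may take $\Gamma=H$, and must show that $\Theta(q_*\TT^{-\xi})\ne0$. Let $m=\dim\xi^H$. By minimality, $V_n-\xi$ is admissible on $V_n-0$. So (\ref{eq:R}) and (\ref{eq:Rinf}) give a map
$$ q_*\TT^{-\xi}\to\Spec\CC_+\wedge\TT^{-m} $$
with effective cofiber, which $\Theta$ inverts. The value of $\Theta$ on the target is nonzero. Indeed, $\pi^\CC_{0,m}(\one/p)=0$ by Morel's connectivity theorem \cite{Mor}, whereas $\pi_0(S^0/p)\ne0$.
\end{proof}

\begin{cor}\label{cor:coloc}
Let $\mathcal A\subset\SH(\BB\Gamma)^\wedge_p$ be the localizing subcategory generated by the orbits $\BB\Lambda_+$, for $\Lambda\subset\Gamma$ closed. Then $p$-complete Betti realization restricts to an equivalence $\mathcal A\simeq(\Sp^\Gamma)^\wedge_p$.
\end{cor}

\begin{proof}
If $E\in\mathcal A$, then $E/p$ is effective. By Theorem~\ref{thm:range}(2) with $j=0$, realization preserves the spectrum of maps from each orbit to $E$. So it is fully faithful on $\mathcal A$. Its image is closed under colimits and contains the generators $\Gamma/\Lambda_+$.
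\end{proof}

\section{Examples}\label{sec:ex}

\subsection*{Stable stems of a reductive group}

Let $G$ be a complex reductive group with maximal compact subgroup $K$. Combining Theorem~\ref{thm:range} with the tom Dieck splitting \cite[Ch.~V]{LMS}, we obtain for all $i$ and all $j\le0$
$$ [S^{i,j},\one/p]_{BG}\cong\bigoplus_{(H)}\pi_i\big((S^{\mathrm{Ad}\,W_H})_{hW_H}/p\big). $$
Here $H$ runs over the conjugacy classes of closed subgroups of $K$, and $W_H=N_K(H)/H$. For $G=\GG_m$ the right side is
$$ \pi_i(S^0/p)\oplus\bigoplus_{n\ge1}\pi_{i-1}(\Sigma^\infty\CC P^\infty_+/p). $$
For finite $G$, the formula also follows from \cite{GH} and \cite{Lev}.

\subsection*{Projective space}

For the trivial group, Theorem~\ref{thm:range} identifies the mod $p$ motivic and topological stable cohomotopy of $\PP^d_\CC$ in weights $j\ge d$. The bound is sharp: in weight $d-1$ the comparison holds for $\PP^{d-1}$, and it fails for the top cell by Proposition~\ref{prop:sharp}. For the group $GL_{d+1}$ there is only one orbit, so the equivariant comparison holds in all weights $j\ge0$.

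\subsection*{A gerbe without real points}

Take the surjection $C_4\to C_2$. A $C_4$-variety is then a complex variety with a conjugate-linear automorphism of order dividing $4$. The stack $\BB C_4$ has no real point, so it is not the classifying stack of a real group. Theorem~\ref{thm:loc} still gives
$$ \SH(\BB C_4)^\wedge_2[t^{-1}]\simeq(\Sp^{C_4})^\wedge_2. $$
Theorems~\ref{thm:ret} and~\ref{thm:base} give $\SH(\BB C_4)[\rho^{-1}]\simeq\Sp^{C_4}[a^{-1}]\simeq\Sp$. By contrast, inverting $\rho$ over a real variety without real points gives zero.

\end{document}
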